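\documentclass[12pt]{amsart}
\allowdisplaybreaks[1]
\usepackage{a4wide,amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[A zero-velocity bound for the Anderson model]{A zero-velocity Lieb--Robinson bound for the Anderson model at every disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

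\begin{abstract}
We prove that the Anderson Hamiltonian $H$ on $\IZ^d$ has Lieb--Robinson velocity zero, in every dimension and for uniformly distributed disorder of any strength. More precisely, there is a $\beta<1$ with
$$
\IE\,|\exp(-itH)(x,y)|\leq C\exp\big(-c\,|x-y|/t^{\beta}\big),\qquad t\geq 1 .
$$
No restriction is placed on the energy, and an arbitrary bounded background potential may be added. As a consequence, the Lieb--Robinson velocity of the disordered Hubbard model is bounded by a positive power of the interaction strength.
\end{abstract}
\maketitle

\section{Introduction}

Every Schr\"odinger group on $\IZ^d$ is exponentially small outside a cone $|x-y|\leq w|t|$, where the velocity $w$ does not depend on the potential. This is the one-particle form of the Lieb--Robinson bound \cite{LR}. For a periodic potential the optimal velocity is positive. For a random potential it is zero whenever there is exponential dynamical localization, as in one dimension \cite{KS} or at strong disorder \cite{Ai}, and this is the source of the zero-velocity bounds of \cite{HSS}. In dimensions $d\geq 3$ and at weak disorder, however, one expects diffusion instead of localization \cite[Problem 3]{Si00} (see also \cite{Si84}). The velocity should then still be zero, but it has been an open problem to show that any part of the ballistic bound can be improved for all times and all energies. \emph{In this paper we prove that the velocity is zero at every disorder, and that the light cone is sublinear by a power.}
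\vspace{2mm}

To be specific, consider the operator
$$
Hf(x)=-\sum_{y\sim x}f(y)+\big(v_0(x)+\lambda\,\omega(x)\big)f(x)
$$
in $\ell^2(\IZ^d)$. Our main result, Theorem \ref{main}, states that for every $w\in(0,1]$,
\begin{align}\label{intro}
\IE\Big[\sup_{|s|\leq t}|\exp(-isH)(x,y)|\Big]\leq C\exp\big(-c\,w^{\gamma}(|x-y|-wt)\big),
\end{align}
where
\begin{itemize}
\item the $\omega(x)$ are independent and uniformly distributed in $[-1,1]$,
\item $\lambda\neq 0$ is arbitrary,
\item $v_0$ is an arbitrary bounded real function,
\item the constants $c,C,\gamma>0$ depend only on $d$, $\lambda$ and $\sup|v_0|$.
\end{itemize}
Optimizing over $w$ gives the light cone $|x-y|\lesssim t^\beta$ with $\beta=\gamma/(1+\gamma)$. Hence the transport exponents of all orders are at most $\beta<1$, and the Combes--Thomas decay rate $\eta$ of the resolvent at $E+i\eta$ improves to $\eta^\beta$ throughout the spectrum. The estimate behind (\ref{intro}) is an operator norm bound, and so it survives an interaction. We show in Theorem \ref{hubbard} that the disordered Hubbard model with coupling $g$ satisfies a Lieb--Robinson bound whose velocity is a positive power of $|g|$, again at any disorder and for all times.

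Let us compare this with earlier work. Diffusion at weak disorder has been established in \cite{ESY,BDH} up to times which are a negative power of $\lambda$, and such finite-time results are carried over to weakly interacting fermions in \cite{FHLT}. The recent preprints \cite{O1,O2} report absolutely continuous spectrum for $d\geq3$ at weak disorder, and pure point spectrum for $d=2$. By \cite{Si90}, the latter implies that the mean square displacement is $o(t^2)$ in two dimensions, without a rate or a bound on the tails. The preprint \cite{Gao} proposes a proof of diffusion for $d=3$, small $\lambda$, and wave packets filtered to an energy interval near the band edge. Within that interval its conclusion is much finer than ours, but it does not concern the full propagator. Sublinear power-law light cones were first obtained for the Fibonacci chain \cite{DLLY}. To our knowledge, for $d\geq 3$ and small $\lambda$ even the bound $o(t^2)$ for the mean square displacement of $\delta_0$ has not appeared before. We do not obtain the conjectured exponent $\beta=1/2$, and our $\beta$ is very close to $1$.

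The proof is an induction on scales. A wave which keeps up the maximal speed of the previous scale has no time to turn back, so that it meets a sequence of independent random slabs, each of them once. Because $H$ is real, each slab contracts the averaged density matrix by a fixed factor in the Hilbert--Schmidt norm. The maximal speed therefore drops by a fixed factor from one scale to the next.

Several ideas are borrowed. Excluding straight runs at all scales goes back to Aizenman and Burchard \cite{AB}. Working in an $\ell^2$ norm, at the price of a polynomial volume factor, is familiar from Carne's bound for Markov chains \cite{Ca}. Rank one perturbations and spectral averaging are used as in \cite{SW}, and the appendix is a variant of Wegner's lower bound on the density of states \cite{We,HM}. Changes of a symmetric scattering matrix at one site also play a central role in \cite{O2}. We use no result of \cite{O1,O2,Gao}.

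\section{The setting}

\subsection{Lattices and cylinders}

Let $d\geq1$, and let $X$ be either $\IZ^d$ or one of the cylinders
$$
X_N:=\IZ\times(\IZ/N\IZ)^{d-1},\qquad N\geq3,
$$
with the nearest neighbor relation $\sim$. We write $|x-y|$ for the graph distance, $B_\ell(x)$ for the closed ball of radius $\ell$, and $h(x):=x_1$ for the first coordinate. Functions on $X$ are identified with multiplication operators. Given $h_0\in\IR$ and $r>0$, the $k$-th \emph{slab} is the set $\{h_0+kr\leq h<h_0+(k+1)r\}$, where $k\in\IZ$. Its indicator function is denoted by $\chi_k$, and $\hat\chi_k:=\chi_{k-1}+\chi_k+\chi_{k+1}$.

The operator norm is $\|\cdot\|$ and the Hilbert--Schmidt norm is $\|\cdot\|_2$. For a random operator $Y$ we set
$$
\tn{Y}:=\big(\IE\|Y\|_2^2\big)^{1/2}.
$$
Multiplication by random contractions, on either side, does not increase this norm.

\subsection{Random Schr\"odinger operators}

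Fix $M\geq 1$. Unless indicated otherwise, $c$ and $C$ are positive constants which depend only on $d$ and $M$.

\begin{definition}
A random potential $v:X\to[-M,M]$ is called \emph{regular on} $R\subset X$, if it is deterministic outside $R$, and if the $v(y)$, $y\in R$, are independent and have densities $\rho_y$ with
$$
M^{-1}1_{I_y}\leq\rho_y\leq M\,1_{I_y}
$$
for some compact intervals $I_y\subset[-M,M]$.
\end{definition}

Note that $|I_y|\geq1/M$. The potential of the introduction is regular on $\IZ^d$ if $M$ is large. With the adjacency operator $\Delta f(x):=\sum_{y\sim x}f(y)$ we put
$$
H:=-\Delta+v,\qquad U_t:=\exp(-itH),\qquad G(z):=(H-z)^{-1}.
$$
As $H$ is real, the kernels of $U_t$ and $G(z)$ are symmetric, and $U_{-t}=\overline{U_t}$. The Kato--Simon estimate of \cite{GK} says that $|U_t(x,y)|\leq\exp(|t|\Delta)(x,y)$, whatever the potential. With $\nu:=6d$ it gives
\begin{align}\label{ks}
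\sum_{y\in X}|U_t(x,y)|\,e^{|x-y|}\leq e^{\nu|t|}.
\end{align}

We recall the dependence of $G(z)$, $\im z>0$, on a single value $v(y)$. By the Schur complement formula,
\begin{align}\label{schur}
G(z)(y,y)=\frac1{v(y)-\Sigma},\qquad G(z)\delta_y=G(z)(y,y)\,\psi,\qquad G(z)=\tilde G+G(z)(y,y)\,\psi\psi^{T},
\end{align}
where the number $\Sigma$, the vector $\psi=\psi_y(z)$ and the operator $\tilde G$ do not depend on $v(y)$, and $\im\Sigma>0$. For $y\in R$ we define the \emph{scattering angle}
$$
\Theta_y=\Theta_y(z):=\int_{I_y}\im G(z)(y,y)\,dv(y)\in(0,\pi),
$$
a function of the other values of the potential.

\section{Scattering by a random slab}

In this section $X=X_N$, and $v$ is regular on a finite set $R$. For $z=E+i\eta$ with $\eta>0$ consider the unitary operator
$$
S(z):=1+2i\eta\,G(z),\qquad\text{which satisfies}\qquad S(z)G(\bar z)=G(z).
$$
Our first lemma shows that, as $v(y)$ varies, $S$ cannot always turn a wave coming from one region into a wave going to a disjoint region.

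\begin{lemma}\label{site}
Let $y\in R$, $\im z,\im z'>0$ and $|\zeta|=1$, and fix the potential away from $y$. Let $\phi_+,\phi_-\in\ell^2(X)$ have disjoint supports, and put $G_y:=G(z)(y,y)$. Then
$$
\Theta_y(z)^2\int_{I_y}\|G_y\phi_+\|^2\,dv(y)\leq4\pi^2\int_{I_y}\big\|G_y\phi_++\zeta S(z')\overline{G_y}\phi_-\big\|^2\,dv(y).
$$
\end{lemma}

\begin{proof}
Write $S=S(z')$, $\Theta=\Theta_y(z)$ and $\vartheta=\arg G_y$. Since $d\vartheta/dv(y)=-|G_y|^2\im\Sigma$, the angle $\vartheta$ is uniformly distributed on an interval of length $\Theta$ under the probability measure on $I_y$ which is proportional to $|G_y|^2dv(y)$. Let $D$ be the mean of $\|e^{2i\vartheta}\phi_++\zeta S\phi_-\|^2$ under this measure. We have to show that $\|\phi_+\|\leq2\pi\sqrt D/\Theta$.

Let $\psi=\psi_y(z')$, and let $P$ and $\bar P$ be the orthogonal projections onto $\psi^\perp$ and $\bar\psi^\perp$. By (\ref{schur}), $PS$ does not depend on $v(y)$. Since $SG(\bar z')\delta_y=G(z')\delta_y$, the unitary $S$ maps $\IC\bar\psi$ onto $\IC\psi$, so that $PS=S\bar P$. The mean of $e^{2i\vartheta}$ has modulus $\sin\Theta/\Theta\leq1-\Theta^2/\pi^2$. Applying $P$ inside the norm, we get
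$$
D\geq\frac{\Theta^2}{\pi^2}\big(\|P\phi_+\|^2+\|\bar P\phi_-\|^2\big).
$$
If $q_\pm$ is the fraction of $\|\psi\|^2$ carried by the support of $\phi_\pm$, then $q_++q_-\leq1$, and the bracket is at least
$$
(1-q_+)\|\phi_+\|^2+(1-q_-)\|\phi_-\|^2\geq\min\{\|\phi_+\|,\|\phi_-\|\}^2 .
$$
Also $\sqrt D\geq\big|\|\phi_+\|-\|\phi_-\|\big|$, as $S$ is unitary. Thus $\|\phi_+\|\leq(\pi/\Theta+1)\sqrt D$.
\end{proof}

The lemma is empty where $\Theta_y$ is small. The next result, whose proof is given in the appendix, says that no wave can be concentrated on such sites. Let
$$
R^\ell:=\{y:B_\ell(y)\subset R\}.
$$

\begin{prop}\label{wegner}
For every $\varepsilon>0$ there are $\ell_0,\eta_0,C_\varepsilon>0$, depending only on $\varepsilon,d,M$, with the following property. If $E\in\IR$, $0<\eta\leq\eta_0$, and if $f\in\ell^2(X)$ is deterministic and vanishes on $R$, then $u=G(E+i\eta)f$ satisfies
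$$
\sum_{y\in R^{\ell_0}}\IE|u(y)|^2\leq\varepsilon\sum_{y\in R}\IE|u(y)|^2+C_\varepsilon\sum_{y\in R}\IE\big[\Theta_y(E+i\eta)\,|u(y)|^2\big].
$$
\end{prop}

Now let $R$ be the union of the five slabs with $|k|\leq2$. The superscript $0$ will refer to the deterministic operator $H^0$ which is obtained from $H$ by setting $v=0$ on $R$. Given $T>0$ and an integer $n\geq20$, the contraction
$$
W:=\chi_nU_T\chi_{n-1}U_T\cdots U_T\chi_{-n}
$$
describes the passage through $R$ at the speed $r/T$. We measure the possibility of faster motion by the number $\cD\geq0$ with
$$
\cD^2:=\int\Big(\sum_{|k|\leq n}\tn{(1-\hat\chi_k)U_s\chi_k}^2+\sum_{10\leq|k|\leq n}\tn{(U_s-U^0_s)\chi_k}^2\Big)\,\sigma_T(ds),
$$
where $\sigma_T$ is the sum of $ds/T$ on $[-T,T]$ and of unit masses at $\pm T$.

\begin{prop}\label{slab}
There are $n\geq20$, $\theta\in(0,1)$ and $r_0,T_0\geq1$, depending only on $d$ and $M$, such that for $r\geq r_0$, $T\geq T_0$ and every deterministic Hilbert--Schmidt operator $0\leq A\leq1$,
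$$
\big\|\IE[WAW^*]\big\|_2\leq(1-\theta)\|A\|_2+\cD .
$$
\end{prop}

\begin{proof}
We will choose $n$ large and then $\theta$ small. Put $a:=\|A\|_2$ and suppose that the inequality fails. Its left hand side is at most $a$, so that
$$
\big\|\IE[WAW^*]\big\|_2>(1-\theta)a,\qquad\cD<\theta a .
$$
We write $Y\approx Y'$ if $\tn{Y-Y'}\leq C_n\sqrt\theta\,a$ with a constant $C_n$ which depends only on $n$. If the operators depend on a continuous time $s$, this refers to the $L^2(ds/T)$ norm of $\tn{Y_s-Y'_s}$ over the indicated range.
\vspace{1mm}

\emph{Step 1: $A$ is carried from slab to slab without loss.} Define
$$
A_{-n}:=\chi_{-n}A\chi_{-n},\qquad A_{k+1}:=\chi_{k+1}U_TA_kU_{-T}\chi_{k+1},
$$
so that $A_n=WAW^*$ and $\|A_k\|_2\leq a$. Compression is an orthogonal projection on the Hilbert--Schmidt class. Hence
$$
\sum_{k=-n}^{n-1}\tn{U_TA_kU_{-T}-A_{k+1}}^2+\tn{A_n-\IE A_n}^2=\|A_{-n}\|_2^2-\|\IE A_n\|_2^2\leq2\theta a^2 .
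$$
In particular $A_k\approx U_{kT}A_0U_{-kT}$, and $\tn{A_0}\geq(1-\theta)a$. Since $A_k=\chi_kA_k$ and $\|A_k\|\leq1$, the bound on $\cD$ yields
\begin{align}\label{steps}
U_sA_k\approx\hat\chi_kU_sA_k\quad(|k|\leq n),\qquad U_sA_k\approx U_s^0A_k\quad(10\leq|k|\leq n),
\end{align}
on the range $|s|\leq T$, and also for each of the values $s=\pm T$.

Let $\tau:=10T$. From $U_{kT+s}A_0\approx U_sA_kU_{kT}$ and (\ref{steps}) we get, after taking adjoints,
\begin{align}\label{where}
A_0U_s1_R\approx0\quad(\tau\leq|s|\leq nT),\qquad A_0U_s\hat\chi_0\approx A_0U_s\quad(|s|\leq T).
\end{align}
Next, $A_{k+1}\approx U^0_TA_kU^0_{-T}$ for $k\leq-11$, and $A_{k-1}\approx U^0_{-T}A_kU^0_T$ for $k\geq11$. As $A_{-n}$ is deterministic and $A_n\approx\IE A_n$, both $A_{\pm10}$ are close to deterministic operators. Thus $A_{\pm10}\approx\IE A_{\pm10}$. Finally, induction over $0\leq j\leq n-10$ gives
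$$
U^0_{\pm jT}A_{\pm10}\approx A_{\pm(10+j)}U_{\pm jT}\approx U_{\pm jT}A_{\pm10}.
$$
With $1_\pm:=\sum_{\pm k>0}\chi_k$, one more use of (\ref{steps}) shows that
\begin{align}\label{free}
U_{\pm s}A_{\pm10}\approx1_\pm U^0_{\pm s}\,\IE A_{\pm10}\qquad(0\leq s\leq(n-10)T).
\end{align}
\vspace{1mm}

\emph{Step 2: Passage to energies.} Let $\eta:=1/(\sqrt n\,T)$ and
$$
G^\pm(E):=G(E\pm i\eta)=\pm i\int_0^\infty e^{\pm iEs-\eta s}\,U_{\pm s}\,ds .
$$
By Plancherel's theorem, $(J^\pm\phi)(E'):=\sqrt{\eta/\pi}\,G^\pm(E')\phi$ defines isometries $J^\pm$ from $\ell^2(X)$ into $L^2(\IR;\ell^2(X))$. We have $J^+=SJ^-$, where $S$ acts as $S(E'+i\eta)$ in the fiber over $E'$. The spectral theorem gives
\begin{align}\label{shift}
\big\|J^\pm U_{\pm\tau}-e^{\mp iE'\tau}J^\pm\big\|^2=2-2e^{-\eta\tau}\leq20/\sqrt n .
\end{align}
Let $J_0^\pm$ be the isometries for $H^0$, and consider the deterministic operators
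$$
F^\pm:=1_\pm J_0^\pm\,\IE A_{\pm10}.
$$
By Plancherel's theorem and (\ref{free}),
\begin{align}\label{det}
\tn{F^\pm-J^\pm U_{\pm\tau}A_0U_{\mp\tau}}\leq\big(C_n\sqrt\theta+2e^{-\sqrt n/2}\big)a,
\end{align}
where the second term accounts for the times $s>(n-10)T$.

For families $\Psi=(\Psi_y(E))_{y\in R,\,E\in\IR}$ of random vectors we use the norm
$$
\|\Psi\|_*^2:=\frac1{2\pi T}\sum_{y\in R}\int_\IR\IE\|\Psi_y(E)\|^2\,dE .
$$
If $\Psi_y(E)=\int e^{iEs}Y_s\delta_y\,ds$, then $\|\Psi\|_*^2=\int\tn{Y_s1_R}^2ds/T$. In particular, a family of the form $YG^\pm(E)\delta_y$ has norm at most $n^{1/4}\tn{Y}$. We will compare
$$
\Psi_y^\pm(E):=F^\pm G^\pm(E)\delta_y\qquad\text{with}\qquad\xi_y(E):=\int_{-\tau}^\tau e^{iEs}A_0U_s\delta_y\,ds .
$$
Note that $\|\xi\|_*\leq\sqrt{20}\,a$. Let $O(\epsilon)$ stand for a family, or a number, of size at most $(Cn^{-1/4}+C_n\sqrt\theta)a$. A change of variables gives
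$$
A_0U_{\mp\tau}G^\pm(E)\delta_y=\pm ie^{\pm iE\tau}\int_{\{\pm s\geq-\tau\}}e^{iEs-\eta(\tau\pm s)}A_0U_s\delta_y\,ds=\pm ie^{\pm iE\tau}\xi_y(E)+O(\epsilon).
$$
Indeed, on $|s|\leq\tau$ the damping factor differs from $1$ by at most $20/\sqrt n$. On $\tau\leq|s|\leq nT$ we use (\ref{where}), and the remaining times contribute at most $n^{1/4}e^{-\sqrt n}a$. Together with (\ref{shift}) and (\ref{det}) this shows
\begin{align}\label{psi}
\Psi^\pm=\pm ie^{\pm i(E-E')\tau}J^\pm\xi+O(\epsilon).
\end{align}
As $J^+=SJ^-$, we arrive at
\begin{align}\label{match}
\Psi^++e^{2i(E-E')\tau}S\Psi^-=O(\epsilon).
\end{align}
\vspace{1mm}

\emph{Step 3: The contradiction.} Fix $y,E,E'$ and let $z=E+i\eta$. In view of (\ref{schur}), the values of $\Psi^+_y(E)$ and $\Psi^-_y(E)$ at $E'$ are $G_y\phi_+$ and $\overline{G_y}\phi_-$, where
$$
\phi_+=(F^+\psi_y(z))(E'),\qquad\phi_-=(F^-\overline{\psi_y(z)})(E').
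$$
These two vectors do not depend on $v(y)$, and they have disjoint supports. So Lemma \ref{site}, the bounds on $\rho_y$ and (\ref{match}) give $\Theta\Psi^+=O(\epsilon)$, where $\Theta$ multiplies by $\Theta_y(E+i\eta)$.

Take $\ell_0,\eta_0$ from Proposition \ref{wegner} with $\varepsilon=1/50$, and let $r_0\geq\ell_0$, $T_0\geq1/\eta_0$. Then the support of $\hat\chi_0$ lies in $R^{\ell_0}$. Since $G(z)$ is symmetric, every component of $\Psi^+_y(E)$ in a fixed orthonormal basis has the form $(G(z)f)(y)$, with a deterministic $f$ supported in the slab $k=10$. We apply Proposition \ref{wegner}, sum over the components and integrate over $E$. By the Cauchy--Schwarz inequality,
\begin{align}\label{contra}
\|\hat\chi_0(y)\Psi^+\|_*^2\leq\tfrac1{50}\|\Psi^+\|_*^2+C\|\Theta\Psi^+\|_*\|\Psi^+\|_* .
\end{align}
By (\ref{psi}) and the second part of (\ref{where}),
$$
\|\hat\chi_0(y)\Psi^+\|_*\geq\sqrt2\,a-O(\epsilon),\qquad\|\Psi^+\|_*\leq\sqrt{20}\,a+O(\epsilon).
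$$
If $n$ is large and then $\theta$ is small, the left hand side of (\ref{contra}) is at least $a^2$, while the right hand side is at most $\frac34a^2$. This is impossible, since $a>0$.
\end{proof}

\section{The Lieb--Robinson bound}

\subsection{Statement}

We can now formulate the main result.

\begin{thm}\label{main}\emph{(Zero-velocity bound)} Let $v$ be regular on $X=\IZ^d$. There are $c,C,\gamma>0$, depending only on $d$ and $M$, such that for all $w\in(0,1]$, $t\geq0$ and $x,y\in\IZ^d$,
$$
\IE\Big[\sup_{|s|\leq t}|\exp(-isH)(x,y)|\Big]\leq C\exp\big(-c\,w^\gamma(|x-y|-wt)\big).
$$
\end{thm}

The proof occupies the next two subsections. We first bound the Hilbert--Schmidt norm of a fast crossing on a cylinder, and then pass to operator norms on $\IZ^d$ by a percolation argument.

\begin{coro}\label{cone}
In the situation of Theorem \ref{main}, let $\beta:=\gamma/(1+\gamma)<1$.

\emph{a)} For all $t\geq1$ one has $\IE\big[\sup_{|s|\leq t}|U_s(x,y)|\big]\leq C\exp(-c|x-y|/t^\beta)$.

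\emph{b)} For all $\beta'>\beta$ and $q>0$ one has, in expectation and almost surely,
$$
\sum_{y}|y|^q\,|U_t(0,y)|^2=O(t^{q\beta'})\qquad\text{as }t\to\infty .
$$

\emph{c)} For all $E\in\IR$ and $\eta\in(0,1]$ one has $\IE|G(E+i\eta)(x,y)|\leq C\eta^{-1}\exp(-c\,\eta^\beta|x-y|)$.
\end{coro}

\begin{proof}
For a) take $w=t^{-1/(1+\gamma)}$. By a), the sum
$$
\sum_{j\geq1}\ \sum_{|y|>j^{\beta'}}|y|^q\sup_{|s|\leq j}|U_s(0,y)|
$$
has finite expectation, and b) follows by unitarity. For c) we may assume $c\leq1/2$ in the theorem. Take $w=\eta^{1/(1+\gamma)}$ and write the resolvent as a Laplace transform.
\end{proof}

Let $c_{x\sigma}$, with $x\in\IZ^d$ and $\sigma=\pm$, be fermionic annihilation operators, and let $n_{x\sigma}=c_{x\sigma}^*c_{x\sigma}$. We denote by $O\mapsto O(t)$ the infinite volume Heisenberg dynamics (cf.\ \cite{NSY}) of the disordered Hubbard Hamiltonian
$$
\sum_{x,y,\sigma}H(x,y)\,c^*_{x\sigma}c_{y\sigma}+g\sum_xn_{x+}n_{x-},\qquad g\in\IR .
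$$
The algebra generated by $c_{x+}$ and $c_{x-}$ is denoted by $\mathfrak A_x$.

\begin{thm}\label{hubbard}
Let $v$ be regular on $\IZ^d$, and let $\gamma$ be as in Theorem \ref{main}. There are $c,C>0$ such that for all $w\in(0,1]$, all $|g|\leq c\,w^{(1+\gamma)(1+d/2)}$, all $O\in\mathfrak A_x$ and all even $O'\in\mathfrak A_y$,
$$
\IE\Big[\sup_{|s|\leq t}\big\|[O(s),O']\big\|\Big]\leq C\|O\|\,\|O'\|\exp\big(-c\,w^\gamma(|x-y|-wt)\big).
$$
\end{thm}

\begin{remark}
1. The constants are uniform in the intervals $I_y$. By conditioning, the results therefore apply to $v_0+\lambda\omega$ for any uniformly bounded random field $v_0$ which is independent of $\omega$.\\
2. Independence at single sites cannot be replaced by a finite range of dependence in general: part b) of the corollary fails for the random dimer model \cite{JSS}. The geometry matters too, since the weakly disordered Anderson model on a regular tree is ballistic \cite{AW}.\\
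3. The proof uses that $H$ is real and that the disorder has a density. It does not cover magnetic fields or purely Bernoulli disorder.
\end{remark}

\subsection{Proof of a crossing estimate for cylinders}

Let $v$ be regular on $X=X_N$. For $t\in\IR$ and $r>0$ define
$$
p(t,r):=\sup_{b\in\IR}\ \tn{1_{\{h\geq b+r\}}U_t1_{\{h<b\}}}.
$$
This is even in $t$, and by transposition it also bounds crossings in the opposite direction. Using (\ref{ks}), and for the second bound also $\|U_t\delta_x\|=1$, we get
\begin{align}\label{apriori}
p(t,r)\leq N^{(d-1)/2}\min\big\{2e^{\nu|t|-r},\ (\nu|t|+3)^{1/2}\big\}.
\end{align}

\begin{prop}\label{cross}
There are $\alpha\in[1/2,1)$, $K\geq8$ and $C_*>0$, depending only on $d$ and $M$, such that $K(1-\alpha)\geq6d+4$ and
\begin{align}\label{hyp}
p(t,r)\leq\bar p(t,r):=N^{(d-1)/2}\Big(\frac{C_*\max\{1,t\}^\alpha}{r}\Big)^K\qquad\text{for all }r>0
\end{align}
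holds for every $t\geq0$.
\end{prop}

We first show that (\ref{hyp}) makes the evolution insensitive to distant potentials.

\begin{lemma}\label{local}
Assume (\ref{hyp}) for all $t\leq T$, with some $T\geq1$, $\alpha\geq1/2$ and $K\geq8$. Consider slabs of width $r$, and let $U'_s$ be the group obtained by setting $v=0$ on a set which does not meet the slabs $k-7,\dots,k+7$. Then
$$
\tn{(U_s-U'_s)\chi_k}\leq6M\,\bar p(T,r)\qquad\text{for all }|s|\leq T .
$$
\end{lemma}

\begin{proof}
Let $D(t,\varrho)$ be the supremum of $\tn{(U_s-U_s')1_{\{b\leq h<b'\}}}$ over all $|s|\leq t$, all $b<b'$, and all modifications of the above kind on sets which do not meet $\{b-\varrho\leq h<b'+\varrho\}$. For $t\leq T$, Duhamel's formula and the identity
$$
U_{2s}-U'_{2s}=(U_s-U_s')U_s+U_s'(U_s-U_s')
$$
give
$$
D(t,\varrho)\leq2Mt\,\bar p(t,\varrho),\qquad D(2t,\varrho+\varrho')\leq2D(t,\varrho)+4\bar p(t,\varrho').
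$$
Put $T_j=2^{-j}T$ and $\varrho_j=2^{-j/4}r$ for $0\leq j\leq j_*$, where $1\leq T_{j_*}<2$. Then $\bar p(T_j,\varrho_j)\leq4^{-j}\bar p(T,r)$, and $\varrho_1+\dots+\varrho_{j_*}+\varrho_{j_*}\leq7r$. Iteration yields
$$
D(T,7r)\leq\sum_{j=1}^{j_*}2^{j+1}\bar p(T_j,\varrho_j)+2^{j_*}D(T_{j_*},\varrho_{j_*})\leq(2+4M)\,\bar p(T,r).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{cross}]
Let $n,\theta,r_0,T_0$ be as in Proposition \ref{slab}. For a large integer $J$, which will depend only on $d$ and $M$, set
$$
m:=16nJ,\qquad K:=m^{3/2},\qquad\alpha:=1-\frac1{4m\log m}.
$$
Then $K(1-\alpha)\geq6d+4$ if $J$ is large. In this proof, $C$ does not depend on $J$ or $C_*$. By (\ref{apriori}) we can choose $C_*$, after $J$, so that (\ref{hyp}) holds for $t\leq mT_0$, and so that its inequality holds for all $t$ when $r\leq mr_0$.

Assume (\ref{hyp}) for all $t\leq T$, where $T\geq T_0$. It suffices to deduce it for $t=mT$. So let $r\geq r_0$ and $\epsilon:=\bar p(T,r)$. Since $m^\alpha/(m-1)\geq e^{3/(4m)}$, it is enough to prove
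\begin{align}\label{goal}
p\big(mT,(m-1)r\big)\leq e^{0.75\sqrt m}\,\epsilon .
\end{align}
\vspace{1mm}

\emph{Step 1: Reduction to a straight run.} Fix $h_0$, use slabs of width $r$, and consider
$$
V:=1_{\{h\geq h_0+mr\}}\,U_T^m\,1_{\{h<h_0+r\}} .
$$
Going from right to left, we insert $1_{\{h<h_0+(k+1)r\}}$ after the $k$-th factor $U_T$. Going from left to right, we then insert $1_{\{h\geq h_0+kr\}}$ at the same places, including $k=0$. Each insertion costs at most $\epsilon$, so that
$$
\tn{V-\chi_mU_T\chi_{m-1}\cdots U_T\chi_0}\leq2m\epsilon .
$$
A run of $j\geq2$ steps has to cover the distance $(j-1)r$. Inserting half-space projections which advance by $(1-1/j)r$ per step turns it into the zero operator. Hence
\begin{align}\label{run}
\tn{\chi_{k+j}U_T\cdots U_T\chi_k}\leq j\,\bar p\big(T,(1-1/j)r\big)\leq j\,e^{K/(j-1)}\epsilon .
\end{align}
\vspace{1mm}

\emph{Step 2: Decoupling.} We split the $m$ steps into the first $m/8$ steps, then $J$ blocks of $2n$ steps, and then the last $3m/4$ steps. The $j$-th block is centered at the slab $k_j=m/8+(2j-1)n$. Let $R_j$ be the union of the slabs with $|k-k_j|\leq2$, and let $\mathcal F$ be the $\sigma$-algebra generated by the potential outside $R_1\cup\dots\cup R_J$.

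In the factors $U_T$ of the $j$-th block we set $v=0$ on all $R_i$ with $i\neq j$. In the first and the last group of steps we set $v=0$ on all $R_i$. By Lemma \ref{local}, the resulting product
$$
\tilde V=Y_+W_J\cdots W_1Y_-
$$
satisfies $\tn{V-\tilde V}\leq Cm\epsilon$. The contractions $Y_\pm$ are $\mathcal F$-measurable, and for large $m$ we have by (\ref{run}) and Lemma \ref{local}
$$
\tn{Y_-}\leq Cm\,e^{9\sqrt m}\epsilon,\qquad\tn{Y_+}\leq Cm\,e^{1.4\sqrt m}\epsilon .
$$
Given $\mathcal F$, the $W_j$ are independent, and each is of the form treated in Proposition \ref{slab}. The corresponding numbers $\cD_j$ are $\mathcal F$-measurable. By (\ref{hyp}), and by Lemma \ref{local} applied to compare the modified groups with $U_s$, they satisfy $\IE\cD_j^2\leq C\epsilon^2$.
\vspace{1mm}

\emph{Step 3: The gain.} Put $A^{(0)}:=Y_-Y_-^*$ and $A^{(j)}:=\IE[W_jA^{(j-1)}W_j^*\,|\,\mathcal F]$. These operators lie between $0$ and $1$. Proposition \ref{slab} gives
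$$
\|A^{(J)}\|_2\leq(1-\theta)^J\|Y_-\|_2+\cD_1+\dots+\cD_J .
$$
By conditional independence,
$$
\IE\big[\|\tilde V\|_2^2\,\big|\,\mathcal F\big]=\operatorname{tr}\big(Y_+^*Y_+A^{(J)}\big)\leq\|Y_+\|_2\,\|A^{(J)}\|_2 .
$$
As $J$ is proportional to $m$, we have $(1-\theta)^Je^{9\sqrt m}\leq1$ for large $J$. The Cauchy--Schwarz inequality now yields $\tn{\tilde V}^2\leq Cm^2e^{1.4\sqrt m}\epsilon^2$. Therefore $\tn V\leq Cm\,e^{0.7\sqrt m}\epsilon$, uniformly in $h_0$, which implies (\ref{goal}) if $J$ is large enough.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $v$ be regular on $X=\IZ^d$, and put $\kappa:=(1-\alpha)/2$.

\begin{prop}\label{metric}
For every $T\geq C$ there is a random pseudometric $\varrho$ on $\IZ^d$ with $\varrho(x,y)\leq|x-y|/2$, such that with $\mu:=9T^{-1-\kappa}$ one has
\begin{align}
\label{m1}&\sum_y|U_t(x,y)|^2e^{2\varrho(x,y)}\leq e^{2+2\mu|t|}\qquad\text{for all $x$, $t$ and every realization},\\
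\label{m2}&\IE\,e^{-\varrho(x,y)}\leq Ce^{-c|x-y|/T}\qquad\text{for all }x,y .
\end{align}
\end{prop}

\begin{proof}
Let $L:=\lceil(e(2d+M)+2\nu+2)T\rceil$, and let $P$ be the Taylor polynomial of degree $L$ of $\exp(-iTH)$. Then $\|U_T-P\|\leq e^{e\|H\|T-L}\leq e^{-T}$. The function $P(x,\cdot)$ is supported in $B_L(x)$ and depends only on the potential there. Call $x$ \emph{bad} if
$$
\sum_{y:\,|x-y|>T^{1-\kappa}}|P(x,y)|>1/T .
$$
For $y\in B_L(x)\setminus\{x\}$, embed $B_L(x)$ into $X_{2L+3}$, taking as the axis a direction in which $x$ and $y$ differ by at least $|x-y|/d$, and extend the potential to a regular one. This does not change $P(x,y)$. So for $|x-y|>T^{1-\kappa}$, Proposition \ref{cross} gives
$$
\IE|P(x,y)|\leq p\big(T,|x-y|/(2d)\big)+e^{-T}\leq CT^{d/2-K\kappa}.
$$
Since $K\kappa\geq3d+2$, Markov's inequality shows that $\IP(x\text{ is bad})\leq CT^{-d-1}$.

Give an edge the length $0$ if one of its endpoints is within distance $L$ of a bad vertex, and the length $1/L$ otherwise. Let $\varrho$ be the associated path pseudometric.
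\vspace{1mm}

\emph{Proof of (\ref{m1}).} Let $\varphi$ be a bounded real function with $|\varphi(x)-\varphi(y)|\leq\varrho(x,y)$, and put $\vartheta:=T^{-\kappa}$. Split $U_T=U'+U''$, where $U'$ contains the matrix entries with $|\varphi(x)-\varphi(y)|\leq\vartheta$. If $U''(x,y)\neq0$, then $|x-y|>T^{1-\kappa}$, and either $|x-y|>L$ or $x$ is not bad. Using (\ref{ks}) for $|x-y|>L$, we find for large $T$
$$
\sum_y|U''(x,y)|\,e^{|\varphi(x)-\varphi(y)|}\leq e\big(1/T+|B_L(x)|e^{-T}\big)+e^{\nu T-L/2}\leq4/T .
$$
As the kernel is symmetric, Schur's test bounds both $\|U''\|$ and $\|e^\varphi U''e^{-\varphi}\|$ by $4/T$. The entire function $\zeta\mapsto e^{\zeta\varphi}U'e^{-\zeta\varphi}$ has norm at most $e^{\nu T+\vartheta|\operatorname{Re}\zeta|}$, again by Schur's test, and at most $1+4/T$ on the imaginary axis. By the Phragm\'en--Lindel\"of principle, its norm at $\zeta=1$ is at most $e^\vartheta(1+4/T)$. Hence
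$$
\|e^\varphi U_Te^{-\varphi}\|\leq e^{\vartheta}(1+8/T)\leq e^{\mu T}.
$$
For $|s|\leq T$ we have $\|e^\varphi U_se^{-\varphi}\|\leq e$, because $\|e^\varphi He^{-\varphi}-H\|\leq4d/L\leq1/T$. Thus $\|e^\varphi U_te^{-\varphi}\|\leq e^{1+\mu|t|}$ for all $t$. Now take $\varphi=\min\{\varrho(x,\cdot),j\}$, apply the operator to $\delta_x$, and let $j\to\infty$.
\vspace{1mm}

\emph{Proof of (\ref{m2}).} Tile $\IZ^d$ by cubes of side $L$, and call a cube \emph{spoiled} if there is a bad vertex within distance $3L$ of it. This has probability at most $C/T$, and these events are independent for cubes at mutual distances greater than $8L$.

Let $k:=\lfloor|x-y|/(dL)\rfloor$. We may assume $k\geq2$. The cubes met by a path from $x$ to $y$ include a self-avoiding chain of $k$ face-adjacent cubes which starts at the cube of $x$. There are at most $(2d)^k$ such chains. In each chain fix at least $c_1k$ cubes at mutual distances greater than $8L$, where $c_1>0$ depends only on $d$. The probability that, for some chain, at least half of these cubes are spoiled is at most $(4d)^k(C/T)^{c_1k/2}$, which is at most $e^{-k}$ for large $T$.

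Outside this event, every path from $x$ to $y$ meets at least $c_1k/2$ well separated cubes which are not spoiled. Within distance $L$ of each of them it makes $L$ consecutive steps of length $1/L$. So $\varrho(x,y)\geq c_1k/2$, and (\ref{m2}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\gamma:=1/\kappa$ and $T:=(C_2/w)^\gamma$. Here $C_2$ is so large that Proposition \ref{metric} applies, that $\mu\leq1$, and that $2\mu\leq cw/T$ with the constant $c$ from (\ref{m2}). By (\ref{m1}),
$$
\sup_{|s|\leq t}|U_s(x,y)|\leq e^{1+\mu t-\varrho(x,y)}.
$$
By (\ref{m2}), the expectation of the right hand side is at most $C\exp\big(-(c/T)(|x-y|-wt)\big)$.
\end{proof}

\subsection{Proof of Theorem \ref{hubbard}}

Keep $T,\mu,\varrho$ as in the last proof. We treat positive times, the negative ones being analogous. Using (\ref{m1}) and the Cauchy--Schwarz inequality for $|x-x'|\leq2\nu t$, and (\ref{ks}) for the other $x'$, we get
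$$
k(t):=\sup_x\sum_{x'}|U_t(x,x')|\,e^{\varrho(x,x')}\leq C(1+t)^{d/2}e^{\mu t}.
$$
The Heisenberg equation and Duhamel's formula give
$$
c_{x\sigma}(t)=\sum_{x'}U_t(x,x')\,c_{x'\sigma}-ig\int_0^t\sum_{x'}U_{t-s}(x,x')\,(c_{x'\sigma}n_{x',-\sigma})(s)\,ds .
$$
Let $f_x(t)$ be the sum of $\|[b(t),O']\|$ over the four operators $b=c_{x\pm},c^*_{x\pm}$. As $O'$ is even, it commutes with $c_{x'\sigma}$ and $c^*_{x'\sigma}$ for $x'\neq y$. By the Leibniz rule,
$$
f_x(t)\leq8\|O'\|\,|U_t(x,y)|+4|g|\int_0^t\sum_{x'}|U_{t-s}(x,x')|\,f_{x'}(s)\,ds .
$$
The bounded function $F(t):=\sup_xf_x(t)\exp\big(\min\{\varrho(x,y),j\}\big)$ therefore satisfies
$$
F(t)\leq C\|O'\|e^{\mu t}+4|g|\int_0^tk(t-s)F(s)\,ds .
$$
We have $\int_0^\infty k(t)e^{-2\mu t}dt\leq C\mu^{-1-d/2}$, and $\mu$ is a constant multiple of $w^{1+\gamma}$. So the assumption on $g$ allows us to absorb the last term in $\sup_te^{-2\mu t}F(t)$. Letting $j\to\infty$, we obtain
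$$
f_x(t)\leq C\|O'\|\,e^{2\mu t-\varrho(x,y)}.
$$
The algebra $\mathfrak A_x$ is spanned by finitely many monomials in the four generators, so that $\|[O(t),O']\|\leq C\|O\|f_x(t)$. The claim follows from (\ref{m2}) and $2\mu\leq cw/T$. \qed

\appendix

\section{A lower bound for the scattering angles}

Here we prove Proposition \ref{wegner}. Let $z=E+i\eta$ with $0<\eta\leq1$. We write $u=u_v$ to show the dependence on the potential, and note that $(H-z)u=0$ on $R$. For $\Lambda\subset R$ put
$$
\cN(\Lambda):=\sum_{y\in\Lambda}\IE|u(y)|^2,\qquad\cS(\Lambda):=\sum_{y\in\Lambda}\IE\big[\Theta_y|u(y)|^2\big],
$$
and let $\cN:=\cN(R)$, $\cS:=\cS(R)$.

Let $a\geq0$ be a finitely supported function and $G_s:=(H+sa-z)^{-1}$. On $\ell^2(\{a>0\})$ one has $\sqrt a\,G_s\sqrt a=(s+\Gamma)^{-1}$ with a matrix $\Gamma$ whose imaginary part is negative definite. A contour integration and the identity $\im G_s=\eta G_s^*G_s$ give the spectral averaging formula
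\begin{align}\label{av1}
\frac\eta\pi\int_\IR\|G_s\sqrt a\,\phi\|^2\,ds=\|\phi\|^2,\qquad\phi\in\ell^2(\{a>0\}).
\end{align}
Since $u_{v+sa}-u_v=-s\,G_sau_v$, it follows that
\begin{align}\label{av2}
\frac\eta\pi\int_\IR\frac{\|u_{v+sa}-u_v\|^2}{s^2}\,ds=\sum_ya(y)|u_v(y)|^2 .
\end{align}
The first lemma says that $\cS$ controls the part of such integrals which stays in the support of the disorder.

\begin{lemma}\label{dir}
Let $\Lambda\subset R$ and $Q:=\prod_{y\in\Lambda}I_y$, and fix the potential outside $\Lambda$. For $|s|\leq1$ let $\Phi_s:D_s\to Q$, $D_s\subset Q$, be jointly measurable maps with $\|\Phi_sv-v\|_\infty\leq|s|$. Assume that each $\Phi_s$ maps Lebesgue measure to a measure with density at most $b$. Then
$$
\eta\int_{-1}^1\int_{D_s}\frac{\|u_{\Phi_sv}-u_v\|^2}{s^2}\,dv\,ds\leq C'\sum_{y\in\Lambda}\int_Q\Theta_y|u_v(y)|^2\,dv,
$$
where $C'$ depends only on $|\Lambda|$, $b$ and $M$.
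\end{lemma}

\begin{proof}
Let $k=|\Lambda|$. We compare both $u_v$ and $u_{\Phi_sv}$ with $u_{v'}$ and average over $\{v'\in Q:\|v'-v\|_\infty\leq|s|\}$, a set of volume at least $(|s|/M)^k$. Then we change the coordinates one at a time. This gives
\begin{align*}
\int_{D_s}\|u_{\Phi_sv}-u_v\|^2dv&\leq\frac{C'}{|s|^k}\iint_{\|v-v'\|_\infty\leq2|s|}\|u_v-u_{v'}\|^2\,dv\,dv'\\
&\leq\frac{C'}{|s|}\sum_{y\in\Lambda}\int_Q\int_{I_y}1_{\{|t-v(y)|\leq2|s|\}}\|u_v-u_{v^{y,t}}\|^2\,dt\,dv,
\end{align*}
where $v^{y,t}$ is $v$ with the value at $y$ replaced by $t$. Integration against $ds/s^2$ produces the weight $|t-v(y)|^{-2}$. Finally, the resolvent identity shows that
$$
\eta\int_{I_y}\frac{\|u_v-u_{v^{y,t}}\|^2}{|t-v(y)|^2}\,dt=\Theta_y|u_v(y)|^2 .\qedhere
$$
\end{proof}

Values near the ends of the intervals need separate care, because they can be varied in only one direction. Fix $0<\delta\leq1/(4M)$. A vertex $y\in R$ is called \emph{low} if $v(y)<\min I_y+\delta$, and \emph{high} if $v(y)>\max I_y-\delta$. It is called \emph{extreme} in either case, and \emph{central} otherwise. Let $\Omega_\Lambda$ be the event that the vertices of $\Lambda$ are all low or all high.

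\begin{lemma}\label{corner}
Let $\Lambda\subset R$ with $|\Lambda|=k\geq30$, let $y\in R\setminus\Lambda$, and put $\Lambda':=\Lambda\cup\{y\}$. Then
\begin{align}
\label{c1}\IE\Big[1_{\Omega_\Lambda}\min_{x\in\Lambda}|u(x)|^2\Big]&\leq(C\delta)^{k/2}\cN(\Lambda)+C_k\cS(\Lambda),\\
\label{c2}\delta\,\IE\big[1_{\Omega_\Lambda}1_{\{y\text{ central}\}}|u(y)|^2\big]&\leq(C\delta)^{k/2}\cN(\Lambda')+C_k\cS(\Lambda'),
\end{align}
where $C$ depends only on $M$, and $C_k$ only on $k$ and $M$.
\end{lemma}

\begin{proof}
By symmetry we may consider low vertices. We prove (\ref{c2}), fixing the potential outside $\Lambda'$. Consider the segments
$$
v(x)=\min I_x+r\,a(x)\quad(x\in\Lambda),\qquad v(y)=b+r\delta,\qquad0\leq r\leq1/M,
$$
where $a\in[0,1]^\Lambda$ has maximum $1$ and $b\in[\min I_y,\max I_y-\delta]$. They lie in $\prod_{x\in\Lambda'}I_x$, and their parts $r\leq\delta$ cover the event in question. In these coordinates Lebesgue measure is the product of $r^{k-1}dr$ and a measure in $(a,b)$.

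Fix a segment, put $a(y):=\delta$, and write $u_r$ for the solution along the whole line. By (\ref{av2}),
$$
Y(r):=\sum_{x\in\Lambda'}a(x)|u_r(x)|^2=\frac\eta\pi\int_\IR\frac{\|u_s-u_r\|^2}{(s-r)^2}\,ds .
$$
Let $Z(r)$ be the contribution of $s\in[r/2,4r]$ to this integral. For the other $s$, and $r'\in[2r,3r]$, we have $|s-r'|\leq5|s-r|$. Hence
$$
Y(r)\leq Z(r)+\frac{6\eta}{\pi r}\|u_{r'}-u_r\|^2+50\,Y(r').
$$
Averaging over $r'$ gives $Y(r)\leq25Z(r)+50\int_2^3Y(tr)\,dt$.

Let $\mathcal Y(\varrho):=\int_0^\varrho Y(r)r^{k-1}dr$ and $\mathcal Z:=\int_0^{1/(4M)}Z(r)r^{k-1}dr$. As $50\cdot2^{-k}\leq3^{-k/2}$, we obtain
$$
\mathcal Y(\varrho)\leq25\,\mathcal Z+3^{-k/2}\,\mathcal Y(3\varrho)\qquad\text{for }\varrho\leq1/(4M).
$$
Iteration, starting from $\varrho=\delta$, yields $\mathcal Y(\delta)\leq50\,\mathcal Z+(4M\delta)^{k/2}\,\mathcal Y(1/M)$.

We integrate this over $(a,b)$. To the term $\mathcal Z$ we apply Lemma \ref{dir} with the maps $r\mapsto r+s$, defined where $r\leq1/(4M)$ and $-r/2\leq s\leq3r$. Their image densities are at most $2^k$. Passing from Lebesgue measure to the law of $v$ costs a factor $M^{2k+2}$. Since $\delta|u(y)|^2\leq Y\leq\sum_{x\in\Lambda'}|u(x)|^2$, this proves (\ref{c2}). The same argument without the vertex $y$ proves (\ref{c1}), because $Y\geq\min_\Lambda|u|^2$.
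\end{proof}

\begin{proof}[Proof of Proposition \ref{wegner}]
If $|E|>M+4d$, then $|u(y)|\leq\frac1{4d}\sum_{x\sim y}|u(x)|$ on $R$. This gives $\cN(R^{j+1})\leq\cN(R^j)/4$, and the claim follows. So let $|E|\leq M+4d$, and let $\ell\geq16$ be an even integer.
\vspace{1mm}

\emph{Step 1: Reduction to central vertices.} Let $y\in R^{120}$. The equation for $u$ at $y+e_1$ shows that there is a $y'\in B_2(y)$ with $h(y')>h(y)$ and $|u(y)|\leq C|u(y')|$. Repeating this, we find $60$ distinct vertices $x\in B_{120}(y)$ with $|u(y)|\leq C|u(x)|$. Either one of them is central, or $30$ of them are all low or all high. We apply (\ref{c1}) to all subsets of $B_{120}(y)$ of size $30$ and sum over $y$. The result is
\begin{align}\label{a1}
\cN(R^{13\ell+120})\leq C\sum_{y\in R^{13\ell}}\IE\big[1_{\{y\text{ central}\}}|u(y)|^2\big]+C\delta^{15}\cN+C\cS .
\end{align}
\vspace{1mm}

\emph{Step 2: Reduction to good vertices.} Give an edge the length $0$ if it has an extreme endpoint, and the length $1$ otherwise. Let $\varrho$ be the resulting pseudometric. Call a central vertex $y$ \emph{good} if $\varrho(x,y)>2\ell$ whenever $|x-y|\geq10\ell$.

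If $y$ is central but not good, then some self-avoiding path of $10\ell$ edges which starts at $y$ has length at most $2\ell$. Such a path contains at least $4\ell$ extreme vertices. Hence $\Omega_\Lambda$ occurs for a set $\Lambda\not\ni y$ of $2\ell$ of its vertices. There are at most $(4d)^{10\ell}$ choices for $\Lambda$, and (\ref{c2}) gives
\begin{align}\label{a2}
\sum_{y\in R^{13\ell}}\IE\big[1_{\{y\text{ central, not good}\}}|u(y)|^2\big]\leq\delta^{-1}(21\ell)^d(4d)^{10\ell}\big((C\delta)^\ell\cN+C_{2\ell}\cS\big).
\end{align}
\vspace{1mm}

\emph{Step 3: Good vertices.} Fix $o\in R^{12\ell}$. Let $\Lambda:=B_{12\ell}(o)$, let $a$ be the indicator function of the central vertices of $\Lambda$, and put
$$
\chi:=\big(1-\varrho(o,\cdot)/\ell\big)_+,\qquad Z:=\frac\eta\pi\int_{-\delta}^\delta\frac{\|u_{v+sa}-u_v\|^2}{s^2}\,ds .
$$
Suppose that $B_{\ell/2}(o)$ contains a good vertex. Then $\chi$ is supported in $B_{11\ell}(o)$. Moreover $\chi\geq1/2$ on $B_{\ell/2}(o)$, and $\chi$ is constant along every edge with an extreme endpoint. Therefore $q:=(H-z)(\chi u)=[H,\chi]u$ satisfies
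$$
q=aq,\qquad\|q\|\leq\frac{2d}\ell\|1_\Lambda u\|,\qquad s\,G_s(a\chi u)=\chi u-G_sq .
$$
By (\ref{av1}) we obtain
$$
\Big(\frac\eta\pi\int_{|s|>\delta}\|G_s(a\chi u)\|^2ds\Big)^{1/2}\leq\Big(\sqrt{\eta/\delta}+\frac{2d}{\delta\ell}\Big)\|1_\Lambda u\| .
$$
Polarizing (\ref{av1}), we also have
$$
\sum_xa(x)\chi(x)|u(x)|^2=\frac\eta\pi\int_\IR\big\langle G_s(a\chi u),G_s(au)\big\rangle\,ds .
$$
We split this integral at $|s|=\delta$ and use the Cauchy--Schwarz inequality and (\ref{av1}) on both parts. The part $|s|\leq\delta$ is at most $\|1_\Lambda u\|\sqrt Z\leq\ell^{-1}\|1_\Lambda u\|^2+\ell Z$. Thus
\begin{align}\label{schnol}
\frac12\sum_{y\in B_{\ell/2}(o)\text{ good}}|u(y)|^2\leq\Big(\sqrt{\eta/\delta}+\frac{3d}{\delta\ell}\Big)\|1_\Lambda u\|^2+\ell Z .
\end{align}
This is trivially true as well if $B_{\ell/2}(o)$ contains no good vertex.

For $|s|\leq\delta$, the map $v\mapsto v+sa$ sends $\prod_{x\in\Lambda}I_x$ into itself, and it is a translation on each of at most $2^{|\Lambda|}$ pieces. So Lemma \ref{dir} gives $\IE Z\leq C'_\ell\,\cS(\Lambda)$. We take expectations in (\ref{schnol}), sum over $o$, and use $|B_{12\ell}|\leq C|B_{\ell/2}|$, which holds uniformly in $N$. This yields
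\begin{align}\label{a3}
\sum_{y\in R^{13\ell}}\IE\big[1_{\{y\text{ good}\}}|u(y)|^2\big]\leq C\Big(\sqrt{\eta/\delta}+\frac1{\delta\ell}\Big)\cN+C'_\ell\,\cS .
\end{align}
\vspace{1mm}

Finally, insert (\ref{a2}) and (\ref{a3}) into (\ref{a1}). Choose $\delta$ so small that $C\delta^{15}\leq\varepsilon/2$ in (\ref{a1}) and $(4d)^{10}C\delta\leq1/2$ in (\ref{a2}). Then choose $\ell$ large, and then $\eta_0$ small. The total coefficient of $\cN$ is now at most $\varepsilon$, which proves the claim with $\ell_0=13\ell+120$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{FHLT} J. Acu\~na Flores, J. Henheik, M. Lemm, D. Toniolo: \emph{Comparing weakly interacting and free quantum dynamics locally.} arXiv:2611.27707.

\bibitem{Ai} M. Aizenman: \emph{Localization at weak disorder: some elementary bounds.} Rev. Math. Phys. 6 (1994), 1163--1182.

\bibitem{AB} M. Aizenman, A. Burchard: \emph{H\"older regularity and dimension bounds for random curves.} Duke Math. J. 99 (1999), 419--453.

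\bibitem{AW} M. Aizenman, S. Warzel: \emph{Absolutely continuous spectrum implies ballistic transport for quantum particles in a random potential on tree graphs.} J. Math. Phys. 53 (2012), 095205.

\bibitem{BDH} A. Black, R. Drogin, F. Hern\'andez: \emph{Self-consistent equations and quantum diffusion for the Anderson model.} Preprint (2025).

\bibitem{Ca} T. K. Carne: \emph{A transmutation formula for Markov chains.} Bull. Sci. Math. 109 (1985), 399--405.

\bibitem{DLLY} D. Damanik, M. Lemm, M. Lukic, W. Yessen: \emph{New anomalous Lieb--Robinson bounds in quasiperiodic XY chains.} Phys. Rev. Lett. 113 (2014), 127202.

\bibitem{ESY} L. Erd\H{o}s, M. Salmhofer, H.-T. Yau: \emph{Quantum diffusion for the Anderson model in the scaling limit.} Ann. Henri Poincar\'e 8 (2007), 621--685.

\bibitem{Gao} Y. Gao: \emph{Quantum diffusion at fixed weak disorder in the three-dimensional Anderson model.} arXiv:2612.44282.

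\bibitem{GK} B. G\"uneysu, M. Keller: \emph{Feynman path integrals for magnetic Schr\"odinger operators on infinite weighted graphs.} arXiv preprint (2017).

\bibitem{HSS} E. Hamza, R. Sims, G. Stolz: \emph{Dynamical localization in disordered quantum spin systems.} Comm. Math. Phys. 315 (2012), 215--239.

\bibitem{HM} P. D. Hislop, P. M\"uller: \emph{A lower bound for the density of states of the lattice Anderson model.} Proc. Amer. Math. Soc. 136 (2008), 2887--2893.

\bibitem{JSS} S. Jitomirskaya, H. Schulz-Baldes, G. Stolz: \emph{Delocalization in random polymer models.} Comm. Math. Phys. 233 (2003), 27--48.

\bibitem{KS} H. Kunz, B. Souillard: \emph{Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires.} Comm. Math. Phys. 78 (1980), 201--246.

\bibitem{LR} E. H. Lieb, D. W. Robinson: \emph{The finite group velocity of quantum spin systems.} Comm. Math. Phys. 28 (1972), 251--257.

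\bibitem{NSY} B. Nachtergaele, R. Sims, A. Young: \emph{Lieb--Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems.} Contemp. Math. 717 (2018), 93--115.

\bibitem{O1} OpenAI: \emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three.} Preprint (2026), github.com/openai/math.

\bibitem{O2} OpenAI: \emph{Pure-point spectrum for the two-dimensional Anderson model at every positive disorder.} Preprint (2026), github.com/openai/math.

\bibitem{Si84} B. Simon: \emph{Fifteen problems in mathematical physics.} In: Perspectives in Mathematics, Birkh\"auser, 1984, 423--454.

\bibitem{Si90} B. Simon: \emph{Absence of ballistic motion.} Comm. Math. Phys. 134 (1990), 209--212.

\bibitem{Si00} B. Simon: \emph{Schr\"odinger operators in the twenty-first century.} In: Mathematical Physics 2000, Imperial College Press, 2000, 283--288.

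\bibitem{SW} B. Simon, T. Wolff: \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians.} Comm. Pure Appl. Math. 39 (1986), 75--90.

\bibitem{We} F. Wegner: \emph{Bounds on the density of states in disordered systems.} Z. Phys. B 44 (1981), 9--15.

\end{thebibliography}

\end{document}
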